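\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[breaklinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[The Paulsen problem for tensors and moment maps]{A dimension-free solution of the Paulsen problem for tensors and moment maps}
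\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Paulsen problem, moment map, tensor scaling, quantum marginals, quiver}
\subjclass[2020]{53D20, 14L24, 15A69, 42C15}

\begin{abstract}
Paulsen's problem asks how far an approximate solution of a scaling problem can be from an exact one. It has been studied for frames and for tuples of matrices, but the methods used there are not known to give dimension-free bounds for tensors. This article shows that the squared distance to the zero set of a moment map is at most a constant times the norm of the moment map, for every unitary representation that is larger than the adjoint representation in a certain sense. The constant depends only on the size of this excess, and not on the group or the dimension. One consequence is that a unit tensor in $(\C^d)^{\otimes 3}$ whose marginals are uniform up to a factor $1\pm\eps$ lies within $C\sqrt{\eps}$ of a unit tensor with exactly uniform marginals, where $C$ is an absolute constant. This rate is optimal. Similar bounds follow for tensors of higher order and for representations of quivers.
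\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many normalization conditions in frame theory, quantum information and invariant theory say that a moment map vanishes. In practice such a condition holds only approximately, and one wants to know whether an exact solution lies nearby, with a bound that survives in high dimension. We begin with the definitions needed to make this precise.

\subsection{Moment maps and the Paulsen problem}

Let $V$ be a complex Hilbert space of dimension $n$, with norm $|\cdot|$. Let $K\subseteq \mathrm{U}(V)$ be a nontrivial compact connected group with Lie algebra $\fk$. Put $\fp:=\ii\fk$, which is a real vector space of Hermitian operators on $V$. The \emph{moment map} sends $v\in V$ to the linear functional
\[
\mu(v):\fp\to\R,\qquad X\mapsto\langle Xv,v\rangle .
\]
We write $\|X\|$ for the operator norm. We equip $\fp$ with the normalized trace norm and its dual with the dual norm:
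\[
N(X):=\frac1n\Tr|X|,\qquad
\|\mu(v)\|:=\sup_{X\in\fp\setminus\{0\}}\frac{|\langle Xv,v\rangle|}{N(X)} .
\]

The guiding example is $V=\C^{d_1}\otimes\cdots\otimes\C^{d_k}$, acted on by $\prod_j\mathrm{SU}(d_j)$. The $j$th \emph{marginal} $\sigma_j(v)$ is the partial trace of $vv^*$ over all factors but the $j$th. Here $\mu(v)=0$ means that all the marginals are scalar. Unit vectors with this property are called locally maximally entangled states.

Paulsen asked how far a frame that is nearly Parseval, with vectors of nearly equal norms, can be from a frame that has both properties exactly. This is a question about the moment map of $\mathrm{SU}(d)$ times a torus. In general form it reads as follows: \emph{can $\dist(v,\mu^{-1}(0))$ be bounded in terms of $\|\mu(v)\|$, without paying for the dimension?}

\subsection{The difficulty with tensors}

The obvious way to correct $v$ is to minimize the norm over its orbit under the complexified group, since minimizers are zeros of $\mu$ \cite{KN}. But the orbit closure may contain no zero near $v$. For frames and matrix tuples, one gets around this by combining estimates special to those actions with a perturbation of $v$ \cite{KLLR,HM}. For a general action, the quantitative theory is governed by a parameter called the weight margin \cite{BFGOWW}. For tensors of order three this parameter is exponentially small in the dimension \cite{FR}. Our main result does not involve it.

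\subsection{The error bound}

For $X\in\fp$, let $X_+$ be the positive part of $X$. Let $\rho(X)$ be the sum of the positive eigenvalues of $\ad X$ on $\fg:=\fk\oplus\fp$. If $X$ lies in a Cartan subspace, then $\rho(X)=\sum_{\alpha>0}|\alpha(X)|$, the sum being over the positive roots.

\begin{definition}
We say that $V$ has \emph{excess} $\kappa>0$ if
\begin{equation}\label{eq:excess}
\Tr X_+-\rho(X)\ \ge\ \kappa\Tr|X|\qquad\text{for all }X\in\fp .
\end{equation}
\end{definition}

This is a condition on the weights of $V$ alone. Adding \eqref{eq:excess} for $X$ and $-X$ shows that $\kappa\le 1/2$. When $K\subseteq\mathrm{SU}(V)$, it holds for some $\kappa>0$ exactly when $\Tr X_+>\rho(X)$ for all $X\ne0$. Throughout the paper, $C$ denotes an absolute constant whose value may change at each occurrence.

\begin{theorem}\label{thm:main}
Suppose that $V$ has excess $\kappa>0$. Let $v\in V$ and $\eps>0$ satisfy $\|\mu(v)\|\le\eps$. Then there is a nonzero $w\in V$ with $\mu(w)=0$ and
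\[
|v-w|^2\le C\kappa^{-1}\log(2/\kappa)\,\eps .
\]
\end{theorem}

The dependence on $\eps$ is optimal, and the dependence on $\kappa$ is optimal up to the logarithm; see Section \ref{sec:examples}. The theorem is proved in Section \ref{sec:proof}.

\begin{remark}
Here is the idea. We move $v$ to a random point $x$ at distance at most $\sqrt\eps$, and minimize $|e^Xx|$ over a large ball $\{N(X)\le L\}$. A plurisubharmonicity argument shows that this usually moves $x$ very little. What must be ruled out is that the minimizer lies on the boundary of the ball. A given $X$ nearly fixes only a fraction of about $e^{-2\Tr X_+}$ of the points $x$, while the volume of the complexified group grows like $e^{2\rho(X)}$. So \eqref{eq:excess} is what a union bound requires. A union bound over a net would lose a factor $\log(1/\eps)$. We avoid this by counting group elements in units of the approximate stabilizer of $v$, whose unknown volume cancels.
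\end{remark}

\subsection{Tensors}

Our second main result solves the Paulsen problem for tensors. The proof is in Section \ref{sec:applications}.

\begin{theorem}\label{thm:tensor}
Let $d_1,\dots,d_k\ge2$, and assume one of the following:
\begin{enumerate}
\item[(a)] $d_1\cdots d_k\ge 3\sum_j d_j(d_j-1)$;
\item[(b)] $k\ge3$ and $d_1=\dots=d_k$.
\end{enumerate}
Let $v\in\C^{d_1}\otimes\cdots\otimes\C^{d_k}$ be a unit vector with $\|d_j\sigma_j(v)-I\|\le\eps_j$ for all $j$. Then there is a unit vector $w$ with $\sigma_j(w)=I/d_j$ for all $j$ and
\[
|v-w|^2\le C(\eps_1+\dots+\eps_k).
\]
\end{theorem}

\subsection{Quivers}

Consider a finite quiver, with loops and multiple arrows allowed, and with a dimension $d_j\ge1$ at each vertex $j$. Let $V$ be the space of families $A=(A_a)$, where $A_a:\C^{d_j}\to\C^{d_l}$ for each arrow $a:j\to l$. Give $V$ the norm $|A|^2=\sum_a\Tr A_a^*A_a$, and let $n=\dim V$. Define
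\[
M_j(A):=\sum_{a\text{ into }j}A_aA_a^*-\sum_{a\text{ out of }j}A_a^*A_a .
\]
Let $\delta_j$ be the sum, over all arrows at $j$, of the dimension at the other end, with loops counted twice. Our third main result is also proved in Section \ref{sec:applications}.

\begin{theorem}\label{thm:quiver}
Let $0<\eta\le1$, and suppose that $\delta_j\ge(2+\eta)d_j$ for all $j$. Let $\eps>0$ and $A\in V$, and suppose that $\|M_j(A)-\lambda_jI\|\le\eps\delta_j/n$ for all $j$, for some real numbers $\lambda_j$. Then there is a nonzero $B\in V$ such that every $M_j(B)$ is scalar and
\[
|A-B|^2\le C\eta^{-1}\log(2/\eta)\,\eps .
\]
\end{theorem}

Two special cases are worth recording. The first is the Paulsen problem for operators, posed in \cite{KLLR}, in the case of square matrices.

\begin{cor}\label{cor:operators}
Let $A_1,\dots,A_m$ be complex $d\times d$ matrices, and let $0<\eps\le1$.
\begin{enumerate}
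\item[(a)] If $m\ge3$, $\|\sum A_aA_a^*-I\|\le\eps$ and $\|\sum A_a^*A_a-I\|\le\eps$, then there are $B_1,\dots,B_m$ with $\sum B_aB_a^*=\sum B_a^*B_a=I$ and $|A-B|^2\le C\eps d$.
\item[(b)] If $m\ge2$ and $\|\sum[A_a,A_a^*]\|\le\eps$, then there are $B_1,\dots,B_m$ with $\sum[B_a,B_a^*]=0$ and $|A-B|^2\le C\eps d$.
\end{enumerate}
\end{cor}

\begin{remark}
All our results are over $\C$, and the proof uses this. We say nothing about dimension-free bounds when the excess is not positive. This leaves out, for example, the case $m=2$ of Corollary \ref{cor:operators}(a).
\end{remark}

\subsection{Related literature}

For frames in dimension $d$ with relative error $\eps$, Kwok, Lau, Lee and Ramachandran \cite{KLLR} gave the first bound on the squared distance that is independent of the number of vectors, namely $O(\eps d^{13/2})$. For tuples of matrices they gave a bound that is polynomial in the size and the number of the matrices. The strategy of perturbing at random and then scaling is theirs. Hamilton and Moitra \cite{HM} improved the bound for frames to $O(\eps d^2)$. Ramachandran \cite{Ram} used geodesic convexity to reach the optimal order $\eps d$ in wide ranges of the parameters. In that normalization the frame has squared norm $d$, so $O(\eps d)$ is the analogue of our bounds. We claim nothing new about frames.

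B\"urgisser et al.\ \cite{BFGOWW} developed scaling theory for arbitrary reductive groups, and Franks and Reichenbach \cite{FR} showed that its parameters are exponentially bad for tensors. For one fixed representation, an inequality $\dist(v,\mu^{-1}(0))^2\le C_V\|\mu(v)\|$ follows from the local normal form of moment maps (Lemma \ref{lem:fixed}), but with no control on $C_V$. To our knowledge, no dimension-free bound was previously available for tensors of order three or more, or for a general class of nonabelian actions.

Two further ideas come from elsewhere. Lemma \ref{lem:psh} is an instance of the minimum principle of Kiselman \cite{Kis}, in the form for group actions due to Loeb \cite{Loeb}. Comparisons between $\Tr X_+$ and $\rho(X)$ appear in the temperedness criterion of Benoist and Kobayashi \cite{BK}.

\subsection{Organization of the paper}

Section \ref{sec:examples} gives two examples that show how sharp the results are. Section \ref{sec:proof}, the core of the paper, proves Theorem \ref{thm:main}. Section \ref{sec:applications} deduces the statements about tensors and quivers. Two technical lemmas are proved in Appendix \ref{sec:appendix}.

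\section{Two examples}\label{sec:examples}

We first show that the rate in Theorem \ref{thm:tensor}, and hence in Theorem \ref{thm:main}, cannot be improved. Let $d\ge4$ be even, and let $\tau$ be a permutation of $\{1,\dots,d/2\}$ without fixed points. For $0<\eps<1$, put $v:=\sqrt{1-\eps}\,u_0+\sqrt\eps\,u_1$, where
\[
u_0:=d^{-1/2}\sum_{j=1}^d e_j\otimes e_j\otimes e_j,\qquad
u_1:=(2/d)^{1/2}\sum_{j=1}^{d/2}e_j\otimes e_{j+d/2}\otimes e_{\tau(j)} .
\]
Any two of the index triples that occur agree in at most one position. So the marginals of $v$ are diagonal, with entries $(1\pm\eps)/d$.

Let $Z$ be diagonal, equal to $1$ on the first $d/2$ basis vectors and to $-1$ on the others. Put $X:=Z\otimes I\otimes I-I\otimes Z\otimes I$. Then $Xu_0=0$, $Xu_1=2u_1$ and $\|X\|=2$. Hence $\langle Xv,v\rangle=2\eps$ and $|Xv|=2\sqrt\eps$. If $w$ has scalar marginals, then $\langle Xw,w\rangle=0$. Expanding around $v$ gives
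\[
2\eps\le4\sqrt\eps\,|v-w|+2|v-w|^2,
\]
and therefore $|v-w|\ge(\sqrt2-1)\sqrt\eps$.

Next we show that the constant must depend on the excess. Let $\mathrm U(1)$ act on $\C^3$ with weights $(1,m,-1)$, where $m\ge1$. The excess is $\kappa=1/(m+2)$, and $v=e_1$ has $\|\mu(v)\|=3\kappa$. If $\mu(w)=0$, then $|w_3|\ge|w_1|$, so
\[
|v-w|^2\ge|1-w_1|^2+|w_1|^2\ge\frac12=\frac{\|\mu(v)\|}{6\kappa}.
\]

\section{Proof of the error bound}\label{sec:proof}

Throughout this section, $V$ has excess $\kappa$, and $v$ and $\eps$ are as in Theorem \ref{thm:main}.

\subsection{Preliminaries}

Let $G=K\exp(\fp)$ be the complexification of $K$, and let $D:=\dim\fp$. Each coset in $K\backslash G$ is $Ke^X$ for a unique $X\in\fp$; for the coset of $g$, we have $e^{2X}=g^*g$. The geodesics of the symmetric space $K\backslash G$ are the curves $s\mapsto Ke^{sY}g$ with $Y\in\fp$. We write $\Leb$ or $dX$ for Lebesgue measure on $\fp$, and $\vol$ for Lebesgue measure on $V$. We let $\omega$ be the volume of the unit ball of $V$, so that a ball of radius $r$ has volume $\omega r^{2n}$.

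Every $X\in\fp$ is conjugate under $K$ to an element of a fixed Cartan subspace $\fa$, and we evaluate roots on that element. The measure $J(X)\,dX$, where
\[
J(X):=\prod_{\alpha>0}\Bigl(\frac{\sinh\alpha(X)}{\alpha(X)}\Bigr)^2,
\]
is invariant under the right action of $G$ on $K\backslash G$ \cite[Chapter I, Section 5]{Hel}. We have $1\le J(X)\le e^{2\rho(X)}$. So \eqref{eq:excess} gives
\begin{equation}\label{eq:J}
J(X)\,e^{-2\Tr X_+}\le e^{-2\kappa nN(X)} .
\end{equation}
It also gives $\rho(X)\le nN(X)$. This is all that is needed for the following lemma, whose proof is in Appendix \ref{sec:appendix}.

\begin{lemma}\label{lem:ratio}
We have $D\le Cn$ and $\Leb\{N(X)\le1\}\le e^{Cn}\Leb\{\|X\|\le1\}$.
\end{lemma}

\subsection{A regularized norm on orbits}

For $g\in G$ and $x\in V$, define
\[
\Lambda(g):=\log\det(I+g^*g)-\log|\det g|,\qquad
u(x,g):=|gx|^2+\frac{2\eps}{n}\Lambda(g).
\]
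Both functions are unchanged when $g$ is multiplied on the left by an element of $K$. Since $\Lambda(e^X)=\Tr\log(2\cosh X)$, we have
\begin{equation}\label{eq:Lambda}
N(X)\le\frac1n\Lambda(e^X)\le N(X)+1 .
\end{equation}
In particular $u(x,\cdot)$ is proper on $K\backslash G$. Let $U(x):=\min_{g\in G}u(x,g)$.

\begin{lemma}\label{lem:psh}
The function $U$ is smooth and plurisubharmonic on $V$.
\end{lemma}

\begin{proof}
The map sending $g$ to its graph is a holomorphic immersion into a Grassmannian, and $\log\det(I+g^*g)$ is a potential for the pullback of the Fubini--Study form. So $\Lambda$ is strictly plurisubharmonic, and $u$ is plurisubharmonic on $V\times G$.

For $Y\in\fp\setminus\{0\}$, the function $\zeta\mapsto u(x,e^{\zeta Y}g)$ has positive Laplacian and depends only on $\operatorname{Re}\zeta$. Thus $u(x,\cdot)$ has positive second derivative along every nonconstant geodesic. Its minimum on $K\backslash G$ is therefore unique and nondegenerate. By the implicit function theorem the minimizer, and with it $U$, depends smoothly on $x$.

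Fix $x_0,a\in V$, and let $Kg_0$ be the minimizer at $x_0$. For small $\zeta\in\C$, the minimizer at $x_0+\zeta a$ is $Ke^{Y(\zeta)}g_0$, where
\[
Y(\zeta)=(\operatorname{Re}\zeta)Y_1+(\operatorname{Im}\zeta)Y_2+O(|\zeta|^2)
\]
for some $Y_1,Y_2\in\fp$. Put $\xi:=Y_1-\ii Y_2\in\fg$. The Hermitian part of $\zeta\xi$ is the linear part of $Y(\zeta)$. So $Ke^{\zeta\xi}g_0$ is within $O(|\zeta|^2)$ of the minimizer, and
\[
u(x_0+\zeta a,e^{\zeta\xi}g_0)=U(x_0+\zeta a)+O(|\zeta|^4).
\]
The left side is subharmonic in $\zeta$. Hence the Laplacian of $\zeta\mapsto U(x_0+\zeta a)$ is nonnegative at $0$.
\end{proof}

Let $\mathcal B$ be the closed ball in $V$ with center $v$ and radius $\sqrt\eps$.

\begin{lemma}\label{lem:half}
The set of $x\in\mathcal B$ such that
\begin{equation}\label{eq:good}
|e^Xx|^2\ge|x|^2-2\eps\,(N(X)+3)\qquad\text{for all }X\in\fp
\end{equation}
has volume at least $\frac12\vol(\mathcal B)$.
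\end{lemma}

\begin{proof}
Since $e^{2X}\ge I+2X$, we have $|e^Xv|^2\ge|v|^2-2\eps N(X)$. With \eqref{eq:Lambda}, this gives $U(v)\ge|v|^2$. By Lemma \ref{lem:psh}, the average of $U$ over $\mathcal B$ is at least $|v|^2$. The average of $|x|^2$ over $\mathcal B$ is at most $|v|^2+\eps$.

Taking $g=I$ shows that $h(x):=|x|^2+2\eps-U(x)$ is nonnegative, and we have just seen that its average is at most $3\eps$. So $h\le6\eps$ on at least half of $\mathcal B$. At such a point, \eqref{eq:Lambda} gives
\[
|e^Xx|^2\ge U(x)-2\eps(N(X)+1)\ge|x|^2-2\eps(N(X)+3).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:min}
Let $x$ satisfy \eqref{eq:good}, and let $L>0$. Let $X$ minimize $|e^Xx|$ on $\{N(X)\le L\}$, and put $w:=e^Xx$. Then $|w-x|^2\le2\eps(L+3)$. If $N(X)<L$, then $\mu(w)=0$.
\end{lemma}

\begin{proof}
The function $s\mapsto|e^{sX}x|^2$ on $[0,1]$ is minimal at $s=1$, so $\langle Xw,w\rangle\le0$. Hence
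\[
\langle x,w\rangle=\langle e^{-X}w,w\rangle\ge|w|^2-\langle Xw,w\rangle\ge|w|^2 .
\]
It follows that $|w-x|^2\le|x|^2-|w|^2$, and \eqref{eq:good} gives the first claim. If $N(X)<L$, then $Ke^X$ is a local minimum of $Kg\mapsto|gx|^2$. Differentiating $|e^{sY}w|^2$ at $s=0$ gives $\langle Yw,w\rangle=0$ for all $Y\in\fp$.
\end{proof}

\subsection{The approximate stabilizer}

Fix $R>0$, and define
\[
S:=\{Y\in\fp:\ \|Y\|\le1,\ |Yv|\le R\}.
\]
This is a symmetric convex body in $\fp$, so $0<\Leb(S)<\infty$. We will not need any other information about its volume. For $X\in\fp$, let
\[
T_X:=(e^{2X}+I)^{-1/2}(e^{2X}-I),\qquad Q_X:=I-(I+\ii X)^{-1}.
\]
We record the scalar inequalities that we need. Let $a\in\R$ and $s\ge0$. Put $t:=|e^{2a}-1|/\sqrt{e^{2a}+1}$ and $q:=|1-(1+\ii a)^{-1}|=|a|/\sqrt{1+a^2}$. Then
\begin{equation}\label{eq:scalar}
q\le|\tanh a|\le t,\qquad 1+t^2\ge\tfrac12e^{2a_+},\qquad |e^{\ii sa}-1|\le(2+s)q .
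\end{equation}
The first follows from $|a|\le|\sinh a|$. For the second, with $p=e^{2a}$, note that
\[
1+t^2-\frac p2=\frac{p^2-3p+4}{2(p+1)}>0 .
\]
The third follows from $|e^{\ii sa}-1|\le\min\{2,s|a|\}$ and $\sqrt{1+a^2}\le1+|a|$. By the spectral theorem, $\|Q_X\|\le1$ and $|Q_Xx|\le|T_Xx|$ for all $x$.

The next lemma shows that if one $X$ nearly fixes a point near $v$, then so do many others.

\begin{lemma}\label{lem:lower}
Suppose that $|x-v|\le R$ and $|e^Xx-x|\le R$, where $X\in\fp$. Then the set
\[
\{X'\in\fp:\ |N(X')-N(X)|\le1,\ |T_{X'}x|\le64R\}
\]
has measure at least $\Leb(S)$ with respect to $J(X')\,dX'$.
\end{lemma}

\begin{proof}
For $Y\in S$, define $X'\in\fp$ by $Ke^{X'}=Ke^Ye^X$, that is, $e^{2X'}=e^Xe^{2Y}e^X$. The map $Y\mapsto X'$ is a right translation of $K\backslash G$. So the image of $S$ has measure $\int_SJ\,dY\ge\Leb(S)$. It remains to check the two inequalities.

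The ordered singular values of $e^Ye^X$ are within a factor $e$ of those of $e^X$. This gives $|N(X')-N(X)|\le1$.

Put $w:=e^Xx$, so that $|w-v|\le2R$. Since $\|Y\|\le1$, we have $|(e^{2Y}-I)v|\le(e^2-1)|Yv|$. Therefore
\[
|e^{2Y}w-x|\le e^2|w-v|+(e^2-1)R+|v-x|\le3e^2R .
\]
Next, $e^X(I+e^{2X'})^{-1}e^X\le e^Xe^{-2X'}e^X=e^{-2Y}$, which shows that $\|(I+e^{2X'})^{-1/2}e^X\|\le e$. Finally,
\[
(e^{2X'}-I)x=e^X(e^{2Y}w-x)+(w-x).
\]
Combining these facts, $|T_{X'}x|\le3e^3R+R\le64R$.
\end{proof}

We now bound the number of such elements from above, again in units of $\Leb(S)$. Let
\[
\mathcal G:=\{X\in\fp:\ |Q_Xv|\le65R\}.
\]

\begin{lemma}\label{lem:cell}
For every $X_1\in\mathcal G$,
\[
\Leb\{X\in\mathcal G:\ \|X-X_1\|\le1\}\le390^D\Leb(S)\prod_{\alpha>0}\bigl(1+\alpha(X_1)^2\bigr).
\]
\end{lemma}

\begin{proof}
Let $X\in\mathcal G$, and suppose that $Y:=X-X_1$ has $\|Y\|\le1$. Define
\[
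Y':=\int_0^\infty e^{-s}\,e^{-\ii sX_1}Ye^{\ii sX_1}\,ds=(I+\ii\ad X_1)^{-1}Y .
\]
Since $e^{\ii sX_1}\in K$, we have $Y'\in\fp$ and $\|Y'\|\le1$. By the last inequality in \eqref{eq:scalar}, $|e^{\ii sX_1}v-v|\le65(2+s)R$. Integrating,
\[
|Y'v-(I+\ii X_1)^{-1}Yv|\le3\cdot65R .
\]
Write $v=(I+\ii X)^{-1}v+Q_Xv$, and use the resolvent identity
\[
\ii\,(I+\ii X_1)^{-1}Y(I+\ii X)^{-1}=Q_X-Q_{X_1}.
\]
This gives $|(I+\ii X_1)^{-1}Yv|\le3\cdot65R$. Thus $|Y'v|\le390R$, and so $Y'\in390\,S$.

The real linear map $\ii\ad X_1$ on $\fp$ has eigenvalues $\pm\ii\alpha(X_1)$ and $0$. So the linear map $Y'\mapsto Y$ has determinant $\prod_{\alpha>0}(1+\alpha(X_1)^2)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:upper}
For $L\ge1$, we have $\Leb\{X\in\mathcal G:\ N(X)\le L+1\}\le(CL)^{Cn}\Leb(S)$.
\end{lemma}

\begin{proof}
Choose a maximal subset of this set whose points are at distance more than $1$ from one another in operator norm. The balls of radius $1/2$ around the chosen points are disjoint and lie in $\{N\le L+3/2\}$. By Lemma \ref{lem:ratio}, there are at most $(2L+3)^De^{Cn}\le(CL)^{Cn}$ points. The balls of radius $1$ around them cover the set.

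Let $M\le D$ be the number of positive roots. If $M\ge1$, then at each chosen point $X_1$ the inequality of arithmetic and geometric means gives
\[
\prod_{\alpha>0}\bigl(1+\alpha(X_1)^2\bigr)\le\Bigl(1+\frac{\rho(X_1)}M\Bigr)^{2M}\le\Bigl(1+\frac{n(L+1)}M\Bigr)^{2M}.
\]
The last expression increases with $M$, and $M\le Cn$, so it is at most $(CL)^{Cn}$. If $M=0$ the product is $1$. Now apply Lemma \ref{lem:cell}.
\end{proof}

\subsection{The volume of the exceptional set}

For $L\ge1$, let $\mathcal Z$ be the set of $x\in V$ such that $|x-v|\le R$ and $|e^Xx-x|\le R$ for some $X\in\fp$ with $N(X)=L$. This set is compact.

\begin{prop}\label{prop:volume}
We have $\vol(\mathcal Z)\le\omega\,\bigl(CL^Ce^{-\kappa L}R\bigr)^{2n}$.
\end{prop}

\begin{proof}
Let $\mathcal W$ be the set of pairs $(x,X)\in V\times\fp$ with
\[
|x-v|\le R,\qquad|N(X)-L|\le1,\qquad|T_Xx|\le64R .
\]
We estimate its measure with respect to $d{\vol}(x)\,J(X)\,dX$ in two ways. By Lemma \ref{lem:lower}, the measure is at least $\vol(\mathcal Z)\Leb(S)$.

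For the upper bound, fix $X$ and suppose that the slice $\mathcal W_X:=\{x:(x,X)\in\mathcal W\}$ contains a point $x_0$. Then $|Q_Xv|\le|T_Xx_0|+|v-x_0|\le65R$, so $X\in\mathcal G$. Moreover, $\mathcal W_X-x_0$ lies in the ellipsoid
\[
\{z:\ |z|^2+|T_Xz|^2\le(130R)^2\}.
\]
By the second inequality in \eqref{eq:scalar},
\[
\vol(\mathcal W_X)\le\frac{\omega\,(130R)^{2n}}{\det(I+T_X^2)}\le\omega\,(CR)^{2n}e^{-2\Tr X_+}.
\]
By \eqref{eq:J} and $\kappa\le1/2$, we get $J(X)\vol(\mathcal W_X)\le\omega\,(CR)^{2n}e^{-2\kappa nL}$. Integrating over $X$ and using Lemma \ref{lem:upper},
\[
\vol(\mathcal Z)\Leb(S)\le\omega\,(CR)^{2n}e^{-2\kappa nL}(CL)^{Cn}\Leb(S).
\]
Dividing by $\Leb(S)$ finishes the proof.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $L:=C_1\kappa^{-1}\log(2/\kappa)$ and $R:=\sqrt{2\eps(L+3)}$, where $C_1\ge1$ is an absolute constant. We have $e^{-\kappa L}=(\kappa/2)^{C_1}$, $L\le C_1(2/\kappa)^2$ and $\kappa/2\le1/4$. So if $C_1$ is large enough, the radius $CL^Ce^{-\kappa L}R$ in Proposition \ref{prop:volume} is at most $\sqrt\eps/2$. Then $\vol(\mathcal Z)\le\frac14\vol(\mathcal B)$.

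By Lemma \ref{lem:half}, there is a nonzero $x\in\mathcal B\setminus\mathcal Z$ that satisfies \eqref{eq:good}. Let $X$ and $w=e^Xx\ne0$ be as in Lemma \ref{lem:min}. Then $|w-x|\le R$ and $|x-v|\le\sqrt\eps\le R$. Since $x\notin\mathcal Z$, we must have $N(X)<L$. Hence $\mu(w)=0$, and $|v-w|^2\le4R^2=8\eps(L+3)$.
\end{proof}

\section{Proofs of the results on tensors and quivers}\label{sec:applications}

To handle finitely many small formats in Theorem \ref{thm:tensor}(b), we use the following qualitative statement. Its proof is in Appendix \ref{sec:appendix}.

\begin{lemma}\label{lem:fixed}
For every finite-dimensional unitary representation $V$ of a compact Lie group, there is $C_V<\infty$ such that $\dist(v,\mu^{-1}(0))^2\le C_V|\mu(v)|$ for all $v\in V$. Here $|\mu(v)|$ is computed with any fixed norm.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:tensor}]
Let $K$ be the image of $\prod_j\mathrm{SU}(d_j)$, and let $n=\prod_jd_j$. An element $X\in\fp$ is a sum of traceless Hermitian matrices $X_j$, each acting on one factor. The partial trace of $X$ onto the $j$th factor is $(n/d_j)X_j$. Partial traces do not increase the trace norm, so $\Tr|X_j|\le d_jN(X)$. Therefore
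\[
|\langle Xv,v\rangle|=\Bigl|\sum_j\Tr X_j\bigl(\sigma_j(v)-I/d_j\bigr)\Bigr|\le N(X)\sum_j\eps_j .
\]
Thus $\|\mu(v)\|\le\eps:=\sum_j\eps_j$. We may assume that $\eps>0$.

If $x_{j,1},\dots,x_{j,d_j}$ are the eigenvalues of $X_j$, then
\[
\rho(X)=\sum_j\sum_{a<b}|x_{j,a}-x_{j,b}|\le\sum_j(d_j-1)\Tr|X_j|\le N(X)\sum_jd_j(d_j-1).
\]
Also $\Tr X_+=nN(X)/2$, because $X$ is traceless. So under (a), $V$ has excess $1/6$. Theorem \ref{thm:main} gives $w_0\ne0$ with scalar marginals and $|v-w_0|^2\le C\eps$. The unit vector $w:=w_0/|w_0|$ satisfies $|v-w|\le2|v-w_0|$, as required.

Under (b), condition (a) fails for only finitely many pairs $(d_1,k)$. For each of these, Lemma \ref{lem:fixed} gives $w_0$ with scalar marginals and $|v-w_0|^2\le C\eps$. If $w_0\neq 0$, we normalize as before. If $w_0=0$, we take $w:=d_1^{-1/2}\sum_je_j^{\otimes k}$, and again $|v-w|\le2=2|v-w_0|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quiver}]
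If all $d_j=1$, then any nonzero $B$ close enough to $A$ will do. Otherwise let $K$ be the image of $\prod_j\mathrm{SU}(d_j)$. A family of traceless Hermitian matrices $X_j$ acts by $(XA)_a=X_lA_a-A_aX_j$ for $a:j\to l$. We have $\langle XA,A\rangle=\sum_j\Tr X_jM_j(A)$. So $\mu(B)=0$ exactly when every $M_j(B)$ is scalar.

Let $\xi_j$ and $\xi_j'$ be uniformly chosen eigenvalues of $X_j$, all independent, and put $b_j:=\E|\xi_j-\xi_j'|$. Let $F_j$ be the distribution function of $\xi_j$. Then
\[
\E|\xi_l-\xi_j'|-\tfrac12(b_j+b_l)=\int_\R(F_j-F_l)^2\,ds\ge0 .
\]
It follows that
\[
\Tr|X|=\sum_{a:j\to l}d_jd_l\,\E|\xi_l-\xi_j'|\ge\frac12\sum_j\delta_jd_jb_j .
\]
On the other hand, $\rho(X)=\frac12\sum_jd_j^2b_j\le\Tr|X|/(2+\eta)$. Since $X$ is traceless, $V$ has excess $\frac12-\frac1{2+\eta}\ge\eta/6$.

Finally, $\E\xi_j'=0$, so Jensen's inequality gives $\Tr|X_j|=d_j\E|\xi_j|\le d_jb_j$. Hence
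\[
|\langle XA,A\rangle|\le\sum_j\frac{\eps\delta_j}{n}\,d_jb_j\le2\eps N(X).
\]
Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:operators}]
For (a), take two vertices of dimension $d$ and $m$ arrows from the first to the second. Then $\delta_j=md\ge3d$ and $\delta_j/n=1/d$. Theorem \ref{thm:quiver}, with $\eps d$ in place of $\eps$, gives $B\ne0$ with $|A-B|^2\le C\eps d$ and
\[
\sum B_aB_a^*=\sum B_a^*B_a=\frac{|B|^2}{d}\,I .
\]
Since $\bigl||A|-\sqrt d\,\bigr|\le\eps\sqrt d$, rescaling $B$ to have norm $\sqrt d$ moves it by at most $C\sqrt{\eps d}$.

For (b), take one vertex of dimension $d$ with $m$ loops. Then $\delta_1=2md\ge4d$ and $\delta_1/n=2/d$. Theorem \ref{thm:quiver} gives $B$ with $|A-B|^2\le C\eps d$ and $\sum[B_a,B_a^*]$ scalar. This matrix is traceless, so it vanishes.
\end{proof}

\appendix

\section{Proofs of the technical lemmas}\label{sec:appendix}

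We use the following standard facts about a simple Lie algebra of rank $r$ and Coxeter number $h$.
\begin{enumerate}
\item[(i)] There are $rh/2$ positive roots. Their heights are less than $h$, and at most $r$ of them have any given height \cite[Chapter 3]{Hum}. Hence
\[
\prod_{\alpha>0}\frac{\hgt(\alpha)}h\ge\Bigl(\frac{h!}{h^h}\Bigr)^r\ge e^{-rh}.
\]
\item[(ii)] Let $H$ be the element of the Cartan subspace with $\alpha(H)=\hgt(\alpha)/h$ for all $\alpha>0$. On an irreducible module, the eigenvalues of $hH$ form a symmetric progression of step $1$. So the norm of $H$ is at most the dimension of the module. On the defining module $E$ of a classical algebra, $\|H\|\le1/2$.
\item[(iii)] If the algebra is classical and $r\ge12$, then every nontrivial irreducible module of dimension at most $r^3/8$ is $E$, $E^*$, or a summand of a tensor product of two of these. See \cite[Theorem 5.1]{Lub}, applied in large characteristic.
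\end{enumerate}

\begin{proof}[Proof of Lemma \ref{lem:ratio}]
Let $M$ be the number of positive roots, and put $\pi(X):=\prod_{\alpha>0}\alpha(X)$ for $X\in\fa$. We first construct $H$ in the positive chamber $\fa_+$ such that
\begin{equation}\label{eq:H}
\|H\|\le1,\qquad\pi(H)\ge e^{-Cn}(2e^2)^{-M}.
\end{equation}
If $K$ is abelian, take $H=0$. Otherwise, index the simple factors of $\fk$ by $j$. Let $D_j$ be their dimensions, and let $H_j$ be the elements from (ii). Decompose $V$ into irreducible modules $V_l$ of dimensions $n_l$. Up to a character of the center, $V_l=\bigotimes_{j\in J_l}V_{lj}$, where $V_{lj}$ is a nontrivial irreducible module of the $j$th factor, of dimension $n_{lj}\ge2$. Let $m_{lj}$ be the maximum of $1$ and the norm of $H_j$ on $V_{lj}$.

We claim that
\begin{equation}\label{eq:m}
D_j\log m_{lj}\le Cn_{lj}.
\end{equation}
If the $j$th factor is classical of rank $r\ge12$ and $n_{lj}\le r^3/8$, then $m_{lj}=1$ by (ii) and (iii). In all other cases $D_j\le Cn_{lj}^{2/3}$, while $m_{lj}\le n_{lj}$ by (ii). This proves \eqref{eq:m}.

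For each $l$ with $J_l\ne\varnothing$, choose $j(l)\in J_l$ for which $n_{lj}$ is largest. Put $\theta_{lj}:=1$ if $j=j(l)$, and $\theta_{lj}:=1/|J_l|$ for the other $j\in J_l$. Define
\[
c_j:=\min_{l:\,j\in J_l}\frac{\theta_{lj}}{m_{lj}}\le1,\qquad H:=\frac12\sum_jc_jH_j .
\]
On $V_l$, the norm of $H$ is at most $\frac12\sum_{j\in J_l}\theta_{lj}\le1$. For $j\in J_l$ with $j\ne j(l)$, we have
\[
D_j\le n_{lj}^2\le n_{lj}\,n_{l\,j(l)}\le2^{2-|J_l|}n_l .
\]
Also $\sum_{j\in J_l}n_{lj}\le n_l$. Together with \eqref{eq:m}, these bounds give
\[
\sum_jD_j\log\frac1{c_j}\le\sum_{l:\,J_l\neq\varnothing}\Bigl(Cn_l+|J_l|\,2^{2-|J_l|}\,n_l\log|J_l|\Bigr)\le Cn .
\]
The $j$th factor has fewer than $D_j$ positive roots, so \eqref{eq:H} now follows from (i).

Next we bound $D$. If $M\ge n$, then \eqref{eq:H} gives $\pi(H)^{1/M}\ge1/C$. By the inequality of arithmetic and geometric means,
\[
M/C\le\rho(H)\le nN(H)\le n .
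\]
So $M\le Cn$ in every case. Since $\fa$ consists of commuting Hermitian operators, $\dim\fa\le n$. Therefore $D=2M+\dim\fa\le Cn$, and $\pi(H)\ge e^{-Cn}$.

It remains to compare the two volumes. Let $P:=\fa\cap\{\|X\|\le1\}$ and $P':=\fa\cap\{N(X)\le1\}$, and let $|\cdot|_\fa$ denote volume in $\fa$. By Weyl's integration formula \cite[Chapter I, Section 5]{Hel},
\[
\frac{\Leb\{N(X)\le1\}}{\Leb\{\|X\|\le1\}}=\frac{\int_{P'}\pi^2}{\int_P\pi^2}.
\]
Diagonalizing $\fa$ identifies it with a subspace of $\R^n$. The $\ell^1$ ball of radius $n$ in $\R^n$ is covered by $C^n$ cubes of side $1$. Each such cube meets $\fa$ in a subset of a translate of $P$. So $|P'|_\fa\le C^n|P|_\fa$. On $P'$ we have $|\pi(X)|\le e^{\rho(X)}\le e^n$. Hence the numerator is at most $e^{Cn}|P|_\fa$.

For the denominator, consider the set $\frac12H+\frac12(P\cap\fa_+)$ and its images under the Weyl group. They lie in $P$ and in distinct chambers, and their total volume is $2^{-\dim\fa}|P|_\fa$. On each of them, $|\pi|\ge2^{-M}\pi(H)$. So the denominator is at least $e^{-Cn}|P|_\fa$.
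\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:fixed}]
We use induction on $\dim V$, for all compact Lie groups $K$ at once. The case $V=0$ is trivial. The moment map ignores the subspace fixed by the identity component of $K$, so we may assume that this subspace is zero. Both sides of the inequality are homogeneous of degree two, and the unit sphere is compact. It therefore suffices to prove the inequality near each unit vector $v_0$. This is clear if $\mu(v_0)\ne0$.

Suppose that $\mu(v_0)=0$. Let $K_0$ be the stabilizer of $v_0$, and let $\mathfrak m$ be the orthogonal complement of its Lie algebra in $\fk$, for an invariant inner product. The local normal form of Marle and Guillemin--Sternberg \cite[Section 2]{SL} gives a diffeomorphism from a neighborhood of the orbit $Kv_0$ to a neighborhood of the zero section in $K\times_{K_0}(\mathfrak m\times W)$. Here $W$ is a unitary representation of $K_0$ of dimension $\dim V-\dim(Kv_0)<\dim V$, and the moment map becomes
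\[
[k,\beta,y]\mapsto k\cdot(\beta+\mu_W(y)).
\]
By induction, there is $y'\in W$ with $\mu_W(y')=0$ and $|y-y'|^2\le C_W|\mu_W(y)|$. Near the zero section, $[k,0,y']$ is a zero of $\mu$ whose squared distance from $[k,\beta,y]$ is at most a constant times $|\beta|^2+|\mu_W(y)|$. The two terms $\beta$ and $\mu_W(y)$ are orthogonal and $\beta$ is bounded, so this is at most a constant times $|\beta+\mu_W(y)|$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} Y.~Benoist and T.~Kobayashi, Tempered reductive homogeneous spaces, \emph{J. Eur. Math. Soc.} \textbf{17} (2015).

\bibitem{BFGOWW} P.~B\"urgisser, C.~Franks, A.~Garg, R.~Oliveira, M.~Walter and A.~Wigderson, Towards a theory of non-commutative optimization: geodesic first and second order methods for moment maps and polytopes, \emph{Proc. 60th FOCS} (2019).

\bibitem{FR} C.~Franks and P.~Reichenbach, Barriers for recent methods in geodesic optimization, \emph{Proc. 36th Computational Complexity Conference} (2021).

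\bibitem{HM} L.~Hamilton and A.~Moitra, The Paulsen problem made simple, \emph{Israel J. Math.} \textbf{246} (2021).

\bibitem{Hel} S.~Helgason, \emph{Groups and Geometric Analysis}, Academic Press, 1984.

\bibitem{Hum} J.~E.~Humphreys, \emph{Reflection Groups and Coxeter Groups}, Cambridge University Press, 1990.

\bibitem{KN} G.~Kempf and L.~Ness, The length of vectors in representation spaces, in \emph{Algebraic Geometry}, Lecture Notes in Math. \textbf{732}, Springer, 1979.

\bibitem{Kis} C.~O.~Kiselman, The partial Legendre transformation for plurisubharmonic functions, \emph{Invent. Math.} \textbf{49} (1978).

\bibitem{KLLR} T.~C.~Kwok, L.~C.~Lau, Y.~T.~Lee and A.~Ramachandran, The Paulsen problem, continuous operator scaling, and smoothed analysis, \emph{Proc. 50th STOC} (2018).

\bibitem{Loeb} J.-J.~Loeb, Action d'une forme r\'eelle d'un groupe de Lie complexe sur les fonctions plurisousharmoniques, \emph{Ann. Inst. Fourier} \textbf{35} (1985).

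\bibitem{Lub} F.~L\"ubeck, Small degree representations of finite Chevalley groups in defining characteristic, \emph{LMS J. Comput. Math.} \textbf{4} (2001).

\bibitem{Ram} A.~Ramachandran, \emph{Geodesic Convex Analysis of Group Scaling for the Paulsen Problem and the Tensor Normal Model}, Ph.D. thesis, University of Waterloo, 2021.

\bibitem{SL} R.~Sjamaar and E.~Lerman, Stratified symplectic spaces and reduction, \emph{Ann. of Math.} \textbf{134} (1991).

\end{thebibliography}

\end{document}
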